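# Spinor modules and mean values of quadratic twists on $\mathrm{GL}_r$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a global function field of odd characteristic whose field of constants is large in terms of $r$. We find, with a power saving, the mean of the central $L$-values of the quadratic twists of any tamely ramified cusp form on $\mathrm{GL}_r$ over $F$. We do the same for any product of such values of total degree $r$. The answer is the one predicted by Conrey, Farmer, Keating, Rubinstein and Snaith. It follows that self-dual cusp forms on $\mathrm{GL}_r$ are determined by these central values. The proof regards a central value as a spinor module, and controls the resulting symmetry on the homology of surface braid groups.

## 1. Introduction and main results

**1.0.1.** Let $\pi$ be an automorphic representation of $\mathrm{GL}_r$ over a global field. We study the mean of $L(\frac12,\pi\otimes\chi)$ as $\chi$ runs through the quadratic characters. The expected answer is given by the recipe of [CFKRS]; see also [DGH]. Allowing $\pi$ to be an isobaric sum, one includes all mixed moments.

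For cuspidal $\pi$ the known methods reach $r\le3$; see [BFH] for $r=3$ over $\mathbb Q$ and [FF] for $r=2$ over function fields. They rest on a group of functional equations which becomes infinite for $r\ge4$, and we know of no earlier asymptotic formula for a cuspidal $\pi$ in that range. Some non-cuspidal $\pi$ of rank four are treated in [BFKR] and [Li]. The closest result in unbounded rank is that of [BDPW] and [MPPR], on the sum of $r$ trivial characters over $\mathbb F_q(t)$ for large $q$.

We solve the problem for all $r$ and all tamely ramified $\pi$, over every function field with $q$ odd and large in terms of $r$.

**1.0.2.** Our starting point is an idea of Lysenko [Ly]. He realizes a central value as the exterior algebra of $H^1$ of a local system, and regards it as a Clifford algebra whose spinor module accounts for the Waldspurger period. These spaces form local systems over the stack of ramified double covers. We use this point of view, but none of the theorems of [Ly].

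The exterior algebra of $H^1(\mathcal E\otimes\chi)$ is itself the spinor module of $H^1((\mathcal E\oplus\mathcal E^*)\otimes\chi)$. So the symplectic endomorphisms of $\mathcal E\oplus\mathcal E^*$ act on the whole family of central values. We show that in low degrees the homology of the family contains only very special representations of this Lie algebra.

**1.0.3. General notation.** Let $X$ be a smooth projective geometrically connected curve over $\mathbb F_q$, with $q$ odd. Write $F$ for its function field, $\mathbb A$ for the adeles, and $q_v=q^{\deg v}$. Fix $\ell\nmid q$ and identify $\Lambda=\bar{\mathbb Q}_\ell$ with $\mathbb C$.

Cuspidal representations are assumed to have unitary central character. By [Laf], such a $\pi$ corresponds to an irreducible lisse Weil sheaf, pure of weight zero, with the same local $L$- and $\epsilon$-factors. We call $\pi$ *tame* if this sheaf is tamely ramified. This holds, for example, if every $\pi_v$ has a nonzero Iwahori-fixed vector.

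We write $\mathcal L(z,\pi)=L(s,\pi)$ with $z=q^{1/2-s}$, and similarly for local factors. The central point is $z=1$.

### 1.1. Mean values

**1.1.1.** Fix a nonempty finite set $\mathsf P$ of places, and put $U=X-\mathsf P$. For $v\in\mathsf P$ fix a character $\chi^0_v:F_v^\times\to\{\pm1\}$. Let $R$ be the sum of the places at which $\chi_v^0$ is ramified.

For a character $\chi:\mathbb A^\times/F^\times\to\{\pm1\}$ let $D_\chi$ be its ramification divisor in $U$. Set
$$\mathcal F_n=\{\chi:\ \chi_v=\chi_v^0\text{ for }v\in\mathsf P,\ \deg D_\chi=n\}.$$
We always take $n$ large and $n\equiv\deg R \bmod 2$. For the other parity $\mathcal F_n$ is empty.

Let $\pi_1,\dots,\pi_k$ be tame cuspidal representations of ranks $r_i$, unramified on $U$, with central characters $\omega_i$. Put $r=\sum r_i$. For $\chi\in\mathcal F_n$ the function $\mathcal L(z,\pi_i\otimes\chi)$ is a polynomial of degree $N_i=r_in+\mathrm{const}$, and
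$$\mathcal L(z,\pi_i\otimes\chi)=\epsilon_i(\chi)\,z^{N_i}\mathcal L(z^{-1},\tilde\pi_i\otimes\chi).$$
Our object is
$$M_n(z)=\frac1{|\mathcal F_n|}\sum_{\chi\in\mathcal F_n}\prod_{i=1}^k\mathcal L(z_i,\pi_i\otimes\chi).$$

**1.1.2.** Let $J\subset\{1,\dots,k\}$. Put $(w_i,\pi_i^J)=(z_i^{-1},\tilde\pi_i)$ for $i\in J$, and $(w_i,\pi_i^J)=(z_i,\pi_i)$ otherwise. Define
$$Z_J(z)=\prod_v\mathbf E_v\Big[\prod_i\mathcal L_v(w_i,\pi^J_i\otimes\chi_v)\Big].$$
For $v\in\mathsf P$ we take $\chi_v=\chi_v^0$. For $v\in U$ the mean $\mathbf E_v$ gives weight $q_v/(2q_v+2)$ to each of the two unramified characters of order at most two, and total weight $1/(q_v+1)$ to the ramified ones. The product continues meromorphically to $|w_i|<q^{1/4}$ (Lemma 6.2.2).

Call $J$ *admissible* if $\prod_{i\in J}\omega_i^2$ is trivial on the ideles of degree zero. In that case $\epsilon_J=\prod_{i\in J}\epsilon_i(\chi)$ is constant on $\mathcal F_n$ (Section 6.1.2).

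**Theorem 1.1.3.** *There are $q_0$ and $\delta>0$, depending only on $r$, with the following property. If $q\ge q_0$, then*
$$\mathrm{Main}_n(z)=\sum_{J\ \mathrm{admissible}}\epsilon_J\Big(\prod_{i\in J}z_i^{N_i}\Big)Z_J(z)$$
*is holomorphic for $\frac12<|z_i|<2$, and*
$$M_n(z)=\mathrm{Main}_n(z)+O(q^{-\delta n})$$
*uniformly for $\frac23\le|z_i|\le\frac32$. The implied constant depends on $X,\mathsf P,\chi^0$ and the $\pi_i$.*

**Remark 1.1.4.** i) This is the formula given by the recipe of [CFKRS]. Taking the $\pi_i$ among $\pi$ and $\tilde\pi$, one gets the integral moments of families of all three symmetry types. Cauchy's formula gives the moments of derivatives.

ii) The bound $q_0$ does not depend on the genus or on the conductors. We have not computed it. We prove nothing for small $q$ or for wildly ramified $\pi_i$.

### 1.2. Determination by central values

Luo and Ramakrishnan [LR] showed that a modular form is determined by the central values of its quadratic twists. Chinta and Diaconu [CD] proved such a result for self-dual forms on $\mathrm{GL}_3$. We obtain it in every rank.

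**Corollary 1.2.1.** *Let $\pi,\pi'$ be self-dual tame cuspidal representations of rank at most $r$, unramified on $U$, and let $q$ be large in terms of $r$. Assume that the root number of $\pi\otimes\chi$, which is constant on $\bigcup_n\mathcal F_n$, is $+1$.*

*i) The mean of $L(\frac12,\pi\otimes\chi)$ over $\mathcal F_n$ is $c+O(q^{-\delta n})$ if $\pi$ is symplectic, and $cn+c'+O(q^{-\delta n})$ if $\pi$ is orthogonal. In both cases $c\ne0$.*

*ii) Suppose that $L(\frac12,\pi\otimes\chi)=b\,L(\frac12,\pi'\otimes\chi)$ for a constant $b$ and all but finitely many $\chi\in\bigcup_n\mathcal F_n$. Then $\pi\cong\pi'$.*

## 2. Strategy of the proof and other results

### 2.1. The spinor symmetry

**2.1.1.** In Sections 2–5, $U$ is the interior of a compact connected oriented surface $\bar U$ with nonempty boundary. On each boundary circle we fix a base point and a sign.

For a nonempty finite set $B\subset U$, let $\mathcal X(B)$ be the finite set of isomorphism classes of double covers of $\bar U-B$ which have monodromy $-1$ around each point of $B$, have the given signs as boundary monodromies, and are trivialized over the base points. It is nonempty for exactly one parity of $|B|$. We view its elements as rank one local systems $\chi$.

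Let $\mathcal E=\bigoplus_\tau E_\tau$ be a local system of rank $r$ on $U$, with $E_\tau$ irreducible of rank $e_\tau$. Set
$$V(B,\chi)=\mathrm{Im}\big(H^1_c(U-B,\mathcal E\otimes\chi)\to H^1(U-B,\mathcal E\otimes\chi)\big),\qquad \mathbb W_B=\bigoplus_{\chi\in\mathcal X(B)}\wedge V(B,\chi).$$
Then $V(B,\chi)=\bigoplus V_\tau$ with $\dim V_\tau=e_\tau|B|+O(1)$. The spaces $\mathbb W_B$ form a local system $\mathbb W$ on the unordered configuration space $\mathrm{Conf}_n(U)$. Here and below, $O(1)$ may depend on $U$ and $\mathcal E$, but not on $n$ or on a homological degree.

**2.1.2.** Give $\mathcal G=\mathcal E\oplus\mathcal E^*$ its standard symplectic form, and put $\mathfrak h=H^0(U,\mathfrak{sp}(\mathcal G))$. Let $V=V(B,\chi)$. By Poincaré duality, the analogous space for $\mathcal G$ is the quadratic space $V\oplus V^*$. So $\mathfrak h$ maps to $\mathfrak{so}(V\oplus V^*)$ and acts on the spinor module $\wedge V$. The construction is natural, so $\mathfrak h$ acts on the local system $\mathbb W$.

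The algebra $\mathfrak h$ has one factor for each class $\{E,E^*\}$ of irreducible constituents. If $k$ of the $E_\tau$ lie in the class, this factor is $\mathfrak{gl}_k$, $\mathfrak{so}_{2k}$ or $\mathfrak{sp}_{2k}$, according as $E$ is not self-dual, symplectic or orthogonal.

Let $h_\tau$ act by $1$ on $E_\tau$, by $-1$ on $E_\tau^*$, and by $0$ on the other summands. The $h_\tau$ span a Cartan subalgebra $\mathfrak t$. The Weyl group permutes them up to sign and preserves the ranks $e_\tau$. On $\bigotimes\wedge^{d_\tau}V_\tau$ the element $h_\tau$ acts by $d_\tau-\frac12\dim V_\tau$. For a weight $\nu$ write $\nu_\tau=\nu(h_\tau)$.

**Definition 2.1.3.** A finite-dimensional $\mathfrak h$-module has *size* $\le s$ if all its weights satisfy $|\nu_\tau|\le se_\tau$ for all $\tau$. It has *depth* $\ge t$ if the highest weights of all its irreducible constituents satisfy $|\nu_\tau|\ge te_\tau$ for all $\tau$.

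A lower bound for the depth passes to subquotients and extensions. A highest weight of a tensor product is a highest weight of one factor plus a weight of the other. Hence
$$\mathrm{depth}(H\otimes H')\ge\mathrm{depth}(H)-\mathrm{size}(H').\tag{2.1}$$

**Theorem 2.1.4.** *There is $\kappa$, depending only on $r$, such that $H_j(\mathrm{Conf}_n(U),\mathbb W)$ has depth at least $\frac n2-\kappa j-O(1)$. The total dimension of this homology is $O(2^{(r+1)n})$.*

### 2.2. Strategy

**2.2.1. Step 1.** We cut the surface open to a disc, and replace the homology of the points in that disc by its degree zero part. The resulting complex $K$ is a module over a noetherian commutative ring $S$. The main new point is that the monodromy of $\mathcal E$ yields an ideal of $S$ which kills the homology of $K$ (Proposition 4.3.1). Invariant theory then bounds the depth of this homology.

Cutting surfaces in this way is used in [Bi] and [EL]. The one-sided variant $K'$ below is the Koszul-type complex of [EVW].

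**2.2.2. Step 2.** We pass from $K$ to the true homology by induction on $j$. This step adapts an argument of [RW] and [MPPR]. Related vanishing theorems, for coefficients whose coinvariants vanish, are proved in [ES] and [Ma]. Our coinvariants do not vanish.

**2.2.3. Step 3.** We multiply $M_n(z)$ by the Weyl denominator of $\mathfrak h$. By Theorem 2.1.4, only the coefficients near the corners of the box $\prod[0,N_i]$ matter, and these are short character sums. Separating main and error terms by irreducible representations goes back to [Sa] and [BDPW].

## 3. Braids in a disc

In this section we describe the local monodromy and introduce the ring $S$.

### 3.1. Local monodromy

**3.1.1.** Let $\mathbb D\subset U$ be a disc with $m\ge1$ points of $B$ in its interior and none on its boundary. Let $\mathcal E_0$ be the space of sections of $\mathcal E$ over $\mathbb D$, and put $L=L(\mathbb D)=H_1(\mathbb D-B,\chi)$. The space $L$ has a basis $x_1,\dots,x_{m-1}$ lying over a chain of arcs joining the points. Its alternating intersection form satisfies $\langle x_i,x_{i+1}\rangle=1$, and $\langle x_i,x_j\rangle=0$ for $|i-j|\ne1$.

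We represent elements of $V=V(B,\chi)$ by compact 1-cycles. For $x\in L$, $u\in\mathcal E_0$ and $v\in V$ we have a class $x\otimes u\in V$ and an intersection number $\langle x,v\rangle\in\mathcal E_0$. The Lie algebra $\mathrm{Sym}^2L$, with the Poisson bracket, acts on $V$ by
$$xy:\ v\mapsto x\otimes\langle y,v\rangle+y\otimes\langle x,v\rangle .$$
It acts on $\wedge V$ by derivations.

For any symplectic space $L$ put $W(L)=\wedge(L\otimes\mathcal E_0)$. This is the spinor module of $L\otimes(\mathcal E_0\oplus\mathcal E_0^*)$, and so an $\mathfrak h$-module of size $\frac12\dim L$.

**Lemma 3.1.2.** *i) The braid group of $\mathbb D$ fixes $\chi$. Its coinvariants in $\wedge V$ are the coinvariants of $\mathrm{Sym}^2L$.*

*ii) Let $m$ be odd, and let $B'$ be obtained from $B$ by replacing the points in $\mathbb D$ by a single point. Then $L$ is symplectic, $\mathcal X(B)=\mathcal X(B')$, and*
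$$V=(L\otimes\mathcal E_0)\oplus V(B',\chi),\qquad\wedge V=W(L)\otimes\wedge V(B',\chi).$$
*The second identity respects the action of $\mathfrak h$. Both are compatible with motions of the points inside and outside $\mathbb D$.*

*Proof.* i) The half twist along the $i$-th arc lifts to a Dehn twist of the double cover. By the Picard–Lefschetz formula it acts as $\exp(cx_i^2)$ with $c\ne0$, and $x_i^2$ acts nilpotently. So the coinvariants are those of the Lie algebra generated by the $x_i^2$. Bracketing $x_i^2$ with $x_{i+1}^2$, and then $x_ix_j$ with $x_{j+1}^2$, produces all monomials.

ii) The covers for $B$ and $B'$ agree outside $\mathbb D$. Since $\chi$ has monodromy $-1$ along $\partial\mathbb D$, the cohomology of this circle with coefficients in $\mathcal G\otimes\chi$ vanishes. The Mayer–Vietoris sequence gives the decomposition. It is orthogonal and natural in $\mathcal G$. $\square$

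Write $\mathbb H$ for a symplectic plane. When $m=3$ we have $L\cong\mathbb H$, and we say that $B$ comes from $B'$ by *tripling* a point.

### 3.2. The ring $S$

**3.2.1.** Fix $0\ne x\in\mathbb H$. Define spaces of coinvariants
$$S_g=W(\mathbb H^g)_{\mathrm{Sym}^2(\mathbb H^g)},\qquad Q_g=W(\mathbb H\oplus\mathbb H^g)_{\mathrm{Sym}^2(\Lambda x\oplus\mathbb H^g)}.$$
The wedge product makes $S=\bigoplus S_g$ a graded ring and $Q=\bigoplus Q_g$ a graded $S$-module, compatibly with $\mathfrak h$. We identify $S_1$ with the $\mathrm{SL}_2$-invariants in $W(\mathbb H)$. These have even degree in the exterior algebra.

The space $S_g$ is a quotient of $S_1^{\otimes g}$, and $Q_g$ is a quotient of $W(\mathbb H)\otimes S_1^{\otimes g}$. The permutations of the $g$ planes lie in the connected group $\mathrm{Sp}(\mathbb H^g)$. Thus $S$ is commutative and generated by $S_1$, and $Q$ is finitely generated. As a ring and a module, they depend only on $r$.

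The group $\pi_1(U)$ acts on $S_1$ through $\mathcal E_0$, commuting with $\mathfrak h$. Let $I\subset S_1$ be the span of the elements $\gamma s-s$, for $\gamma\in\pi_1(U)$ and $s\in S_1$.

**Lemma 3.2.2.** *For $g\ge2$, the module $(S/IS)_g$ has depth at least $g$.*

*Proof.* Consider the linear forms on $W(\mathbb H^g)$ that factor through $(S/IS)_g$. They are killed by $\mathfrak{sp}(\mathbb H^g)$. They are also fixed by any $\gamma\in\pi_1(U)$ acting on just one of the $g$ summands $\mathbb H\otimes\mathcal E_0$. Their annihilator $\mathfrak a\subset\mathfrak{gl}(\mathbb H^g\otimes\mathcal E_0)$ is therefore a Lie algebra that contains $\mathfrak{sp}(\mathbb H^g)$ and is stable under conjugation by these elements.

Let $i\ne j$ and $u\in\mathrm{End}(\mathbb H)$. Conjugating an off-diagonal element of $\mathfrak{sp}(\mathbb H^g)$, we see that $\mathfrak a$ contains the element whose $(i,j)$ block is $u\otimes\gamma$, whose $(j,i)$ block is $-u^*\otimes\gamma^{-1}$, and whose other blocks vanish.

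For a class $\{E,E^*\}$, let $\mathfrak g_E$ be $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$ of $\mathbb H^g\otimes E$, according as $E$ is not self-dual, symplectic or orthogonal. The action of $\gamma^{-1}$ on $E$ is the transpose of that of $\gamma$ on $E^*$. By the density theorem, the group algebra of $\pi_1(U)$ surjects onto the product of the algebras $\mathrm{End}(E)$ over the distinct irreducible constituents of $\mathcal G$. Hence $\mathfrak a$ contains all the off-diagonal blocks of each $\mathfrak g_E$ separately. These blocks generate $\mathfrak g_E$, so $\mathfrak a\supset\prod\mathfrak g_E$.

Now we use skew Howe duality [Ho]. For the pairs $(\mathfrak{sl}_N,\mathfrak{gl}_k)$, $(\mathfrak{so}_N,\mathfrak{so}_{2k})$ and $(\mathfrak{sp}_N,\mathfrak{sp}_{2k})$ acting on $\wedge(\Lambda^N\otimes\Lambda^k)$, the invariants of the first algebra contain only representations of the second whose highest weights have all coordinates $\pm N/2$. In our case $N=2ge_\tau$. $\square$

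For a subspace $I'\subset S_1$ and a graded $S$-module $N$, write $\mathrm{Kos}(I',N)=\wedge^\bullet I'\otimes N$ for the Koszul complex. It is graded so that $I'$ has degree one.

**Corollary 3.2.3.** *Let $N$ be $S$ or $Q$. The degree $g$ part of the homology of $\mathrm{Kos}(I,N)$ has depth at least $g-O(1)$. That of $\mathrm{Kos}(S_1,N)$ vanishes for $g>g_0$, where $g_0$ depends only on $r$.*

*Proof.* The homology of $\mathrm{Kos}(I',N)$ is a finitely generated module over $S/I'S$. Apply Lemma 3.2.2 and (2.1) for the first claim. For the second, $S/S_1S=\Lambda$. $\square$

## 4. Complexes attached to a cut surface

In this section we carry out Step 1.

### 4.1. The complexes $K$ and $K'$

**4.1.1.** Fix a closed disc $\mathbb D_0\subset U$ and put $\Sigma=U-\mathbb D_0$. Place $f\ge1$ *frozen* points inside $\mathbb D_0$. From now on we also trivialize the covers over one further point of $\mathbb D_0$. The discs to which we apply Lemma 3.1.2 will avoid this point.

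Adding the frozen points to a configuration in $\Sigma$, we get a local system $\mathbb W_{n,f}$ on $\mathrm{Conf}_n(\Sigma)$. Up to isomorphism it does not depend on the positions chosen in $\mathbb D_0$. Write $\mathbb W_n=\mathbb W_{n,f}$ for the value $f\in\{1,2\}$ that makes it nonzero.

**4.1.2.** Cut $\Sigma$ along disjoint arcs $\lambda_1,\dots,\lambda_h$, each with an end on $\partial\mathbb D_0$, so that an open disc $\Omega$ remains. Identify $\Omega$ with the open unit square, with both sides of every arc on the right edge and the other three edges on $\partial\mathbb D_0$. From now on $\mathcal E_0$ is the space of sections of $\mathcal E$ over $\Omega$.

A *column* of a configuration is the set of its points in $\Omega$ with a given abscissa, when this set is nonempty. Prescribing the sizes of the columns from left to right, and the number of points on each arc, defines a cell of $\mathrm{Conf}_n(\Sigma)$. Its codimension is $n$ minus the number of columns. This is the Fox–Neuwirth decomposition ([FN], [Bi]). It has $O(2^n)$ cells.

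By Poincaré duality $H_j=H_c^{2n-j}$. So the homology of $\mathbb W_n$ is computed by a complex $C_*$, where $C_j$ is the sum of the fibres of $\mathbb W_n$ over the cells of codimension $j$. The differential is a signed sum of parallel transports along two kinds of moves:

- splitting a column into two;
- pushing a nonempty set of points off the arcs to form a new last column.

**4.1.3.** Let $K(n)$ be the quotient of $C_*$ by the subcomplex generated by the cells having a column of at least two points. The second move preserves this set of cells. So passing to the quotient replaces the complex of the points in $\Omega$ by its $H_0$. Thus
$$K_a(n)=\bigoplus_YH_0(Y,\mathbb W_n),$$
where $Y$ runs through the spaces of configurations with prescribed numbers of points on the arcs, $a$ in total. The differential is the cubical one, $\sum_p\pm(\mathrm{push}_p^+-\mathrm{push}_p^-)$. Here $p$ runs through the points on the arcs, and $\mathrm{push}^\pm_p$ moves $p$ into $\Omega$ on one side or the other.

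Let $\lambda_0$ be the vertical segment of abscissa $\frac12$, and $\Omega'$ the open left half of the square. Define $K'_a(n)=H_0(Y',\mathbb W_n)$, where $Y'$ is the space of configurations with $a$ points on $\lambda_0$ and $n-a$ points in $\Omega'$. Its differential is $\sum_p\pm\mathrm{push}^-_p$, with all pushes going to the left.

We call $\Omega$ the *hub* of $K$, and $\Omega'$ the hub of $K'$. Let $\tilde K(n)\subset K(n)$ and $\tilde K'(n)\subset K'(n)$ be the subcomplexes in degrees $a<n$, where the hub is not empty.

### 4.2. The action of $S$

**4.2.1.** Take a configuration $B$ with a point in the hub, and triple that point. By Lemma 3.1.2 ii), the fibre becomes $W(\mathbb H)\otimes\mathbb W_B$. For $s\in S_1$ and $w\in\mathbb W_B$, define $s\cdot w$ as the class of $s\otimes w$.

Let $L$ be the space attached to a disc in the hub containing all the hub points. Tripling replaces $L$ by $L\oplus\mathbb H$, and $\mathrm{Sym}^2L\subset\mathrm{Sym}^2(L\oplus\mathbb H)$. By Lemma 3.1.2 i), the operation therefore descends to $H_0$. It does not depend on the chosen point, because the points of the hub can be exchanged by a motion. It commutes with the pushes.

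**Lemma 4.2.2.** *Let $n$ run through a class modulo $2$. Then $\bigoplus_n\tilde K(n)$ is an $\mathfrak h$-equivariant complex of $S$-modules. Its term of degree $a$ is either $S\otimes R_a$, with $S_g$ placed at $n=a+2g+1$, or $Q\otimes R_a$, with $Q_g$ placed at $n=a+2g+2$. Here $R_a$ is a finite-dimensional $\mathfrak h$-module of size at most $\frac a2+O(1)$. The same holds for $\tilde K'$.*

*Proof.* Suppose the hub has $2g+1$ points. Obtain them from one point by $g$ triplings, and apply Lemma 3.1.2 to the hub. The coinvariants are $S_g\otimes\mathbb W_{B'}$ with $|B'|\le a+3$.

Suppose the hub has $2g+2$ points. Obtain them from two points by $g$ triplings. Apply Lemma 3.1.2 ii) to a disc containing the hub points and one frozen point. Its space $L$ is $\mathbb H\oplus\mathbb H^g$, and that of the hub is $\Lambda x\oplus\mathbb H^g$. So the coinvariants are $Q_g\otimes\mathbb W_{B'}$, again with $|B'|\le a+3$.

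In both cases $\mathbb W_{B'}$ does not depend on $g$, and the operation of 4.2.1 is the product of 3.2.1. $\square$

### 4.3. The effect of the global monodromy

**Proposition 4.3.1.** *The subspace $I$ kills the homology of $\bigoplus_n\tilde K(n)$. The whole of $S_1$ kills the homology of $\bigoplus_n\tilde K'(n)$.*

*Proof.* **Step 1.** Let $\lambda$ be one of the arcs $\lambda_1,\dots,\lambda_h$. We allow any number $f$ of frozen points and write $K(n,f)$.

Put a frozen point $z$ just beyond an end of $\lambda$ on $\partial\mathbb D_0$. Moving $z$ a short way into $\Omega$, on either side of $\lambda$, defines chain maps $\iota_\pm:K(n,f)\to K(n+1,f-1)$. Moving it onto the end of $\lambda$ defines a map $\eta$ of degree one. This motion is disjoint from the pushes of all other points. If we list $z$ first among the points on the arcs, we get
$$d\eta+\eta d=\iota_+-\iota_-.$$

Now put a frozen point $p$ beyond the end of $\lambda$ and triple it. Let $s$ be an invariant in $W(\mathbb H)$, formed with the sections of $\mathcal E$ over $\mathbb D_0$. By Lemma 3.1.2 ii), $w\mapsto s\otimes w$ is a chain map $K(n,f)\to K(n,f+2)$. Release two of the three points, one after the other. We see that $\iota_+^2(s\otimes w)$ and $\iota_-^2(s\otimes w)$ are homologous for every cycle $w$.

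**Step 2.** Let $s_\pm\in S_1$ be the transports of $s$ to $\Omega$ on the two sides of $\lambda$. We claim that
$$\iota_\pm^2(s\otimes w)=s_\pm\cdot w\qquad\text{for }w\in\tilde K(n).\tag{4.1}$$

Let $w$ be represented in $\wedge V$, where $V=V(B,\chi)$. The two released points lie in a small disc $\mathbb D\subset\Omega$ that misses $B$. Let $x$ span $L(\mathbb D)$, and let $V^+$ be the space attached to $B$ together with these two points.

A point $b\in B$ and a path from $b$ to $\mathbb D$ determine a thin disc containing three points. Lemma 3.1.2 ii) then gives a decomposition
$$V^+=(\mathbb H_b\otimes\mathcal E_0)\oplus V,$$
where $\mathbb H_b$ has a basis $x,y_b$ with $\langle x,y_b\rangle=1$. The left side of (4.1) is the class of $s_\pm\otimes w$ computed with $b=p$. The right side is the class of $s_\pm\otimes w$ computed with $b$ in the hub.

Both decompositions split the filtration
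$$x\otimes\mathcal E_0\ \subset\ \mathrm{Ker}\langle x,\cdot\rangle\ \subset\ V^+.$$
They identify its graded pieces with $\mathcal E_0$, $V$, $\mathcal E_0$ in the same way. For the middle piece, the identification is obtained by representing a class by a cycle that misses $\mathbb D$. So the two decompositions differ by an automorphism that is the identity on the graded pieces.

Take $b$ in the hub. The element $xy_b$ acts on the three summands by $-1,0,1$, and it kills the vector $s_\pm\otimes w$ computed with $b$. Hence our two vectors differ by a sum of eigenvectors of $xy_b$ with negative eigenvalues. Since $xy_b$ lies in the Lie algebra of the hub, these vanish in the coinvariants. This proves (4.1).

**Step 3.** We have $s_+=\gamma s_-$, where $\gamma$ is the loop that crosses $\lambda$ once. These loops generate $\pi_1(U)$, so the elements $s_+-s_-$ span $I$. The bounding chains of Step 1 have degree at most $n$, so they lie in $\tilde K(n+2)$. This proves the first claim.

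For $K'$ take $\lambda=\lambda_0$. There are only pushes to the left, so Step 1 shows that $\iota_-$ is null-homotopic. By (4.1), every $s\in S_1$ kills the homology. $\square$

### 4.4. The homology of $K$ and $K'$

**Proposition 4.4.1.** *i) $H_a(K(n))$ has depth at least $\frac n2-4a-O(1)$.*

*ii) There is $c_0$, depending only on $r$, such that $H_a(K'(n))=0$ for $n>4a+c_0$.*

*iii) $H_0(K'(n))=H_1(K'(n))=0$ for $n\ge1$.*

*Proof.* i) The claim is empty for $a\ge n-1$, so we may replace $K$ by $\tilde K$. Consider the double complex $\wedge^pI\otimes\tilde K_a(n-2p)$.

First take homology in the Koszul direction. By Lemma 4.2.2, Corollary 3.2.3 and (2.1), the contribution of $\tilde K_a$ has depth at least $\frac{n-a}2-\frac a2-O(1)$. So the total homology in degree $a$ has depth at least $\frac n2-a-c$, for a constant $c$.

Now take homology in the other direction. By Proposition 4.3.1 the first differential vanishes, so
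$$E^2_{p,a}=\wedge^pI\otimes H_a(\tilde K(n-2p)).$$
Thus $H_a(\tilde K(n))=E^2_{0,a}$ is built from a submodule of the total homology in degree $a$, and from subquotients of the $E^2_{p,a-p+1}$ with $p\ge2$.

The module $\wedge^pI$ has size at most $p$. By induction on $a$, the depth of $E^2_{p,a-p+1}$ is at least
$$\tfrac{n-2p}2-4(a-p+1)-c-p\ \ge\ \tfrac n2-4a-c .$$

ii) Repeat the argument with $S_1$ and $\tilde K'$, and put $c_0=2g_0+2$. The total homology in degree $a$ vanishes for $n>a+c_0$. By induction, $E^2_{p,a-p+1}$ vanishes for $n>2p+4(a-p+1)+c_0$. For $p\ge2$ this bound is at most $4a+c_0$.

iii) Write $\mathrm{Br}_n$ for the braid group and $W$ for the fibre. Then $K'_a(n)=W_{\mathrm{Br}_{n-a}}$, and $K'_1\to K'_0$ is the projection. It is an isomorphism for $n=1$. For $n\ge2$ the image of $K'_2$ is that of $(1-\sigma)W$, where $\sigma$ is the half twist of the last two points. The claim follows, since $\mathrm{Br}_{n-1}$ and $\sigma$ generate $\mathrm{Br}_n$. $\square$

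## 5. Proof of Theorem 2.1.4

### 5.1. An intermediate complex

**5.1.1.** Refine the cells of 4.1.2 by also prescribing the number of points on $\lambda_0$, and by recording the columns on its left and on its right separately. There is one new move. A nonempty set of points leaves $\lambda_0$ and forms an adjacent column on the left or on the right.

Let $\mathcal C$ be the quotient of the refined complex by the subcomplex generated by the cells having a column of at least two points in $\Omega'$. As in 4.1.3, this replaces the complex of the points in $\Omega'$ by its $H_0$.

Subdivision gives a chain map from the refined complex to $C_*$. It kills the cells with a point on $\lambda_0$, and sends every other cell to the cell containing it. It induces a map $\mathcal C\to K(n)$.

**Lemma 5.1.2.** *The map $\mathcal C\to K(n)$ is a quasi-isomorphism.*

*Proof.* Filter both sides by the number $a$ of points on $\lambda_1,\dots,\lambda_h$. Filter the graded pieces of $\mathcal C$ further by the number $m_0$ of points in $\Omega'$. The part with $m_0=n-a$ is a subcomplex, and it maps isomorphically to $K_a(n)$.

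Suppose $m_0<n-a$. In the corresponding graded piece, the cells with no point on $\lambda_0$ form a subcomplex. The move that pushes all the points of $\lambda_0$ to the right is a bijection from the other cells onto these. So the piece is the cone of an isomorphism, and is acyclic. $\square$

**5.1.3.** Now filter $\mathcal C$ by the number $m$ of points in $\Omega'\cup\lambda_0$. The differential does not increase $m$. Let $\Sigma'=\Sigma-(\Omega'\cup\lambda_0)$, which is isotopic to $\Sigma$. The part with $m=0$ is a subcomplex $\mathcal C_0$, and it computes $H_*(\mathrm{Conf}_n(\Sigma),\mathbb W_n)$.

Let $m\ge1$. Choose a disc containing the $m$ points and either all the frozen points or all but one, so that it contains an odd number of points. By Lemma 3.1.2 ii), the local system becomes $W(L)\boxtimes\mathbb W_{n-m}$, with $\dim L\le m+1$. Here the extra trivialization in $\mathbb D_0$ ensures that $L$ stays constant when the points of $\Sigma'$ move. Therefore
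$$H_i(\mathrm{gr}_m\mathcal C)=\bigoplus_aG_{m,a}\otimes H_{i-a}(\mathrm{Conf}_{n-m}(\Sigma),\mathbb W_{n-m}),\tag{5.1}$$
where $G_{m,a}$ is the homology in degree $a$ of the complex $K'(m)$ formed with coefficients in $W(L)$. It has size at most $\frac{m+1}2$.

On the configurations in $\Omega'\cup\lambda_0$, both $W(L)$ and $\mathbb W_m$ are tensor products of one and the same local system with a nonzero constant one. This follows from Lemma 3.1.2 ii), applied to a disc containing the $m$ points, together with one frozen point if $m$ is even. So Proposition 4.4.1 shows that
$$G_{m,a}\ne0\quad\Longrightarrow\quad a\ge2\ \text{ and }\ m\le4a+c_0\le(c_0+8)(a-1).\tag{5.2}$$

### 5.2. End of the proof

**5.2.1.** Put $\kappa=c_0+9$, and let $c$ be the constant in Proposition 4.4.1 i). We show by induction on $j$ that $H_j(\mathrm{Conf}_n(\Sigma),\mathbb W_n)$ has depth at least $\frac n2-\kappa j-c$ for all $n$. By Lemma 5.1.2 we have an exact sequence
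$$H_{j+1}(\mathcal C/\mathcal C_0)\to H_j(\mathrm{Conf}_n(\Sigma),\mathbb W_n)\to H_j(K(n)).$$
The last term has the required depth. The first is built from subquotients of the summands of (5.1) with $i=j+1$. By (5.2), these involve only homological degrees $j+1-a<j$. By induction, (2.1) and (5.2), their depth is at least
$$\tfrac{n-m}2-\kappa(j+1-a)-c-\tfrac{m+1}2\ \ge\ \tfrac n2-\kappa j-c .$$

**5.2.2.** Marking a point gives a finite cover of $\mathrm{Conf}_{n+1}(U)$. By transfer, $H_j(\mathrm{Conf}_{n+1}(U),\mathbb W)$ is a direct summand of the homology of this cover. The cover fibres over $U$, with fibre homotopy equivalent to $\mathrm{Conf}_n(\Sigma)$. On the fibre, $\mathbb W$ is a direct summand of $\mathbb W_{n,1}$.

As $U$ has the homotopy type of a finite graph, our group is built from subquotients of boundedly many copies of $H_j$ and $H_{j-1}$ of $(\mathrm{Conf}_n(\Sigma),\mathbb W_n)$. This gives the bound on the depth. The bound on the dimension follows because there are $O(2^n)$ cells and $\mathbb W_n$ has rank $O(2^{rn})$. $\square$

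## 6. Mean values

In this section we prove Theorem 1.1.3 and Corollary 1.2.1. We return to the notation of Section 1 and assume $q>32$. The letter $A$ denotes constants depending only on $r$.

### 6.1. Short character sums

For an effective divisor $\mathfrak f$ on $U$, define $\chi(\mathfrak f)$ multiplicatively, with $\chi(v)=0$ if $\chi$ is ramified at $v$. The following count of characters with prescribed local behaviour is standard; compare [Wo].

**Lemma 6.1.1.** *We have $|\mathcal F_n|\asymp q^n$. Let $\omega$ be a tame unitary idele class character, unramified on $U$. Up to an error $O(2^n4^{\deg\mathfrak f}q^{-n/2})$:*

*i) the mean of $\chi(\mathfrak f)$ over $\mathcal F_n$ is $\prod_{v\mid\mathfrak f}\frac{q_v}{q_v+1}$ if $\mathfrak f$ is twice a divisor, and is $0$ otherwise;*

*ii) the mean of $\omega(D_\chi)\chi(\mathfrak f)$ is $0$ if $\omega^2$ is nontrivial on the ideles of degree zero.*

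*Proof.* Put $T=\mathsf P\cup\mathrm{supp}\,\mathfrak f$, and choose unramified quadratic or trivial characters $\chi^0_v$ for $v\mid\mathfrak f$. Let $\mathrm{Sel}_T$ be the group of $\xi\in F^\times/F^{\times2}$ with even valuation outside $T$. Let $\psi_\xi$ be the character of $F(\sqrt\xi)$, and put $\chi^0(\xi)=\prod_{v\in T}\chi_v^0(\xi)$.

A reduced divisor $D$ on $X-T$, together with the $\chi_v^0$, defines a character of $\prod_{v\in T}F_v^\times\times\prod_{v\notin T}\mathcal O_v^\times$. It extends to $\mathbb A^\times/F^\times\mathbb A^{\times2}$ exactly when $\chi^0(\xi)\psi_\xi(D)=1$ for all $\xi\in\mathrm{Sel}_T$. It then has $|\mathrm{Pic}(X-T)/2|$ extensions. This number is $O(1)$ and equals $2^{-|T|}|\mathrm{Sel}_T|$. So the sum of $\omega(D_\chi)$ over the $\chi\in\mathcal F_n$ with the chosen components is
$$2^{-|T|}\sum_{\xi\in\mathrm{Sel}_T}\chi^0(\xi)\sum_{\deg D=n}(\omega\psi_\xi)(D).$$

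The inner sum is the coefficient of $u^n$ in $L^T(u,\omega\psi_\xi)/L^T(u^2,\omega^2)$. Here $u=q^{-s}$, and the Euler factors at $T$ are omitted. By Weil's bound, this quotient is $O(2^{\deg T})$ on the circle $|u|=\frac12q^{-1/2}$. So the coefficient is $O(2^{n+\deg T}q^{n/2})$, plus the contribution of a pole inside the circle.

A pole occurs only if $\omega\psi_\xi$ is trivial in degree zero, which never happens in case ii). For $\omega=1$ it happens for the two constant classes $\xi$. Since $n\equiv\deg R$, each contributes $c_Xq^n\prod_{v\in T}\frac{q_v}{q_v+1}$, with $c_X>0$ independent of $T$. It remains to multiply by $\chi(\mathfrak f)$ and to sum over the choices of $\chi_v^0$ for $v\mid\mathfrak f$. $\square$

**6.1.2.** For $v\in U$ the representation $\pi_{i,v}$ is unramified. So the quotient $\epsilon_v(\pi_i\otimes\chi)/\epsilon_v(\chi)^{r_i}$ of local root numbers equals $\omega_i(v)$ raised to the sum of the conductor exponents of $\chi_v$ and of the additive character. For $v\in\mathsf P$ this quotient depends only on $\chi_v^0$. The global root number of a quadratic character is $1$. Hence
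$$\epsilon_i(\chi)=c_i\,\omega_i(D_\chi),$$
with $c_i$ independent of $\chi$ and $n$.

If $J$ is admissible, then $\prod_{i\in J}\omega_i=\beta_J^{\deg}\psi_\xi$ for some $|\beta_J|=1$ and $\xi\in\mathrm{Sel}_{\mathsf P}$. We have $\psi_\xi(D_\chi)=\chi^0(\xi)$, because $\chi(\xi)=1$. So $\epsilon_J$ is a constant times $\beta_J^n$.

### 6.2. The Weyl denominator

**6.2.1.** Let $E_i$ be the sheaf attached to $\pi_i$, and put $\mathcal E=\bigoplus E_i$. Over $\bar{\mathbb F}_q$, each $E_i$ is a sum of pairwise non-isomorphic irreducible sheaves $E_\tau$, which the Frobenius $\mathrm{Fr}$ permutes cyclically. Define $\mathcal G$, $\mathfrak h$ and $\mathfrak t$ over $\bar{\mathbb F}_q$ as in 2.1.2. Then $\mathrm{Fr}$ acts on $\mathfrak h$ with eigenvalues of modulus one.

Let $z=(z_1,\dots,z_k)$ act on $E_i$ by $z_i$ and on $E_i^*$ by $z_i^{-1}$. The fixed subalgebra of this torus in $\mathfrak h$ is $\mathfrak t$. Let $\mathfrak n$ be the sum of the weight spaces of weights $z_i/z_j$ for $i<j$, and $z_iz_j$ for $i\le j$. It is the nilradical of a Borel subalgebra, and it is stable under $\mathrm{Fr}$. Put
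$$\Delta(z)=\det(1-z\,\mathrm{Fr}\mid\mathfrak n).$$

Each weight space in $\mathfrak n$ lies in the space of geometric homomorphisms between two irreducible sheaves. That space is zero, or has a basis permuted cyclically by $\mathrm{Fr}$ up to scalars. So $\Delta$ is a product of *distinct* factors of the form $1-\beta z_i$ or $1-\beta z_iz_j^{\pm1}$, with $|\beta|=1$.

**Lemma 6.2.2.** *The function $\Delta Z_J$ is a Laurent monomial times a power series in $w$ that converges for $|w_i|<q^{1/4}$.*

*Proof.* Let $\mathcal E_J\subset\mathcal G$ be the sum of the sheaves attached to the $\pi_i^J$. For $v\in U$ the mean $\mathbf E_v$ removes the odd powers of $q_v^{-1/2}$. So the Euler factor is
$$1+q_v^{-1}\,\mathrm{tr}\big(z^{\deg v}\mathrm{Fr}_v\mid\mathrm{Sym}^2\mathcal E_J\big)+O\big(q_v^{-2}\max(1,|w_1|,\dots,|w_k|)^{4\deg v}\big).$$
The factors at $\mathsf P$ are holomorphic for $|w_i|<q^{1/2}$. By the trace formula,
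$$Z_J(z)=\frac{\det\big(1-q^{-1}z\,\mathrm{Fr}\mid H^1_c(U_{\bar{\mathbb F}_q},\mathrm{Sym}^2\mathcal E_J)\big)}{\det(1-z\,\mathrm{Fr}\mid\mathfrak u_J)}\;\Pi_J(z).\tag{6.1}$$
Here $\Pi_J$ is an Euler product that converges absolutely for $|w_i|<q^{1/4}$, and $\mathfrak u_J=H^0(U_{\bar{\mathbb F}_q},\mathrm{Sym}^2\mathcal E_J)$.

Since $\mathrm{Sym}^2\mathcal G=\mathfrak{sp}(\mathcal G)$, the space $\mathfrak u_J$ is a sum of weight spaces of $\mathfrak h$, no two of them opposite. Opposite weight spaces are dual. So the denominator in (6.1) divides $\Delta$ in the ring of Laurent polynomials. $\square$

### 6.3. Coefficients far from the corners

Put $t=n/4r$.

**Proposition 6.3.1.** *If $t<d_i<N_i-t$ for some $i$, then the coefficient of $z^d$ in $\Delta M_n$ is $O(A^nq^{-t/(2r\kappa)})$.*

*Proof.* **Step 1.** For $v\in\mathsf P$ write $\chi_v^0$ as the character of $F_v(\sqrt{a_v})$, where $a_v$ has valuation $0$ or $1$. The $a_v$ trivialize $\mathcal O(-R)$ along $\mathsf P$.

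Let $\mathcal M_n$ classify the following data: a divisor $D\in\mathrm{Conf}_n(U)$, a line bundle $\mathcal N$ with $\mathcal N^2\cong\mathcal O(-D-R)$, and a trivialization of $\mathcal N$ along $\mathsf P$ whose square is the given one. This is a finite étale cover of $\mathrm{Conf}_n(U)$. It carries the universal double cover $\mathrm{Spec}(\mathcal O\oplus\mathcal N)$. The map $\mathcal M_n(\mathbb F_q)\to\mathcal F_n$ has fibres of cardinality $2^{|\mathsf P|-1}$.

The spaces $V$ of 2.1.1, with a half Tate twist, form a lisse sheaf $\mathbb V$ on $\mathcal M_n$. It is pure of weight zero by [De]. The algebra $\mathfrak h$ acts on $\wedge\mathbb V$ over $\bar{\mathbb F}_q$, compatibly with $\mathrm{Fr}$. Put $H_j=H_c^{2n-j}(\mathcal M_{n,\bar{\mathbb F}_q},\wedge\mathbb V)$, and let $z$ act on it through $\mathbb V$. The trace formula gives
$$M_n(-z)=|\mathcal M_n(\mathbb F_q)|^{-1}\sum_j(-1)^j\,\mathrm{tr}(z\,\mathrm{Fr}\mid H_j).$$
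By [De], the eigenvalues of $\mathrm{Fr}$ on $H_j$ have modulus at most $q^{n-j/2}$.

**Step 2.** Lift $X$, $\mathsf P$ and the $a_v$ to the ring $\mathcal W$ of Witt vectors of $\bar{\mathbb F}_q$. The tame sheaf $\mathcal E$ lifts to $U_{\mathcal W}$, and the geometric tame fundamental group is a quotient of the one in characteristic zero [SGA1, XIII]. So $\mathcal M_n$, $\mathbb V$ and the action of $\mathfrak h$ lift as well.

The ordered configuration space of $U_{\mathcal W}$ is the complement of a relative normal crossings divisor in a smooth proper $\mathcal W$-scheme, by the construction of [FM]. Every lisse sheaf on it is tame along this divisor, whose generic points have characteristic zero. Hence its cohomology with compact supports is the same on both geometric fibres ([SGA1, XIII]; compare [EVW, §7]).

Apply this to the direct image of $\wedge\mathbb V$, take invariants of the symmetric group, and compare with complex cohomology. We get an isomorphism of $\mathfrak h$-modules $H_j\cong H_j(\mathrm{Conf}_n(U(\mathbb C)),\mathbb W)$. So Theorem 2.1.4 applies to $H_j$.

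**Step 3.** The complex $\wedge^\bullet\mathfrak n\otimes H_j$ gives
$$\Delta(z)\,\mathrm{tr}(z\,\mathrm{Fr}\mid H_j)=\sum_p(-1)^p\,\mathrm{tr}\big(z\,\mathrm{Fr}\mid H_p(\mathfrak n,H_j)\big).$$
By Kostant's theorem [Ko], each $\mathfrak t$-weight $\nu$ of $H_p(\mathfrak n,H_j)$ is at bounded distance from a Weyl conjugate of a highest weight of $H_j$. Thus $|\nu_\tau|\ge e_\tau(\frac n2-\kappa j)-O(1)$ for all $\tau$.

Only weights fixed by $\mathrm{Fr}$ contribute to the trace. For these, $\nu_\tau$ is the same for all constituents $E_\tau$ of $E_i$. The exponent of $z_i$ is $d_i=\frac12N_i+\sum\nu_\tau$, the sum being over these constituents. Therefore
$$|d_i-\tfrac12N_i|\ge r_i\big(\tfrac n2-\kappa j\big)-O(1).$$
Our hypothesis on $d_i$ forces $j\ge t/(r\kappa)-O(1)$. We conclude using $\Delta(-z)=\Delta(z)$, the bound on the eigenvalues, and the bound on the dimension. $\square$

### 6.4. Proof of Theorem 1.1.3

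**6.4.1.** Every remaining exponent $d$ belongs to exactly one *corner* $J$, meaning that $d_i\ge N_i-t$ for $i\in J$ and $d_i\le t$ for $i\notin J$. By the functional equations,
$$M_n(z)=\Big(\prod_{i\in J}z_i^{N_i}\Big)\frac1{|\mathcal F_n|}\sum_\chi\ \prod_{i\in J}\epsilon_i(\chi)\prod_{i=1}^k\mathcal L(w_i,\pi_i^J\otimes\chi).$$
A coefficient of $\Delta M_n$ in the corner $J$ involves only the coefficients of $w^\mu$ in this mean with $|\mu|\le n/4+O(1)$.

Expand the $L$-functions as Dirichlet series. By purity, the coefficient of $w^\mu$ is a linear combination of values $\chi(\mathfrak f)$ with $\deg\mathfrak f\le|\mu|$, whose coefficients have total absolute value $O(A^{|\mu|}q^{|\mu|/2})$. Apply Lemma 6.1.1 and 6.1.2. Up to $O(A^nq^{-3n/8})$, the mean of the coefficient is the coefficient of $w^\mu$ in $\epsilon_JZ_J$ if $J$ is admissible, and is zero otherwise.

By Lemma 6.2.2, the coefficient of $w^\mu$ in $\Delta Z_J$ is $O(q^{-|\mu|/5})$. So we may complete each corner to the full series, at a cost of $O(A^nq^{-t/5})$ when $\frac12\le|z_i|\le2$. Together with Proposition 6.3.1, this gives
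$$\Delta M_n=\Delta\,\mathrm{Main}_n+O(A^nq^{-2\delta n})\qquad\text{for }\tfrac12\le|z_i|\le2,\tag{6.2}$$
with $\delta>0$ depending only on $r$. Choose $q_0>32$ with $A\le q_0^\delta$. The error is then $O(q^{-\delta n})$.

**6.4.2.** It remains to divide by $\Delta$. By 6.1.2,
$$\Delta\,\mathrm{Main}_n=\sum_Jc_J(z)\Big(\beta_J\prod_{i\in J}z_i^{r_i}\Big)^n,$$
with $c_J$ holomorphic and independent of $n$.

Let $z$ be a zero of $\Delta$ with all $|z_i|=1$. By (6.2), this sum tends to zero as $n$ grows in its parity class. It is a linear combination of $n$-th powers of numbers of modulus one, so it vanishes for all such $n$.

The zero set of each factor of $\Delta$ is a translate of a subtorus. A holomorphic function on it that vanishes on its compact part vanishes identically. As the factors of $\Delta$ are distinct, $\mathrm{Main}_n$ is holomorphic.

Choose distinct numbers $\rho_i\in(\frac32,2)$. On the tori $|z_i|=\rho_i^{\pm1}$ the function $|\Delta|$ is bounded below, so $M_n-\mathrm{Main}_n=O(q^{-\delta n})$ there. The maximum principle, applied in each variable, completes the proof. $\square$

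### 6.5. Proof of Corollary 1.2.1

i) The central character of $\pi$ is quadratic, so the root number is constant by 6.1.2. Write $Z=Z_\emptyset$. The main term is $Z(z)+z^{N_1}Z(z^{-1})$.

At $z=1$ the Euler factors of $Z$ are nonzero; for $v\in U$ they are positive, by self-duality. The numerator in (6.1) is nonzero by [De]. So $Z$ is regular and nonzero at $1$ if $\pi$ is symplectic, and has a simple pole there if $\pi$ is orthogonal. Let $Z^*\ne0$ be its leading coefficient in $1-z$. The main term at $z=1$ is $2Z^*$ in the first case, and $N_1Z^*+\mathrm{const}$ in the second.

ii) By i), the root number of $\pi'$ on the family is also $+1$, since otherwise all its central values would vanish.

Fix $v\in U$ and add it to $\mathsf P$, once with $\chi_v^0$ trivial and once with $\chi_v^0$ ramified. This is allowed because $q_0$ does not depend on $\mathsf P$, and it gives two subfamilies of the original one. Their Euler products differ only at $v$. So the ratio of the two constants $Z^*$ is $L_v(\frac12,\pi)$. The same holds for $\pi'$.

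Comparing the means in i), we get $L_v(\frac12,\pi)=L_v(\frac12,\pi')$ for all $v\in U$. Hence the normalized Hecke eigenvalues satisfy $a_\pi(v)-a_{\pi'}(v)=O(q_v^{-1/2})$, and
$$\sum_v|a_\pi(v)-a_{\pi'}(v)|^2q_v^{-s}$$
stays bounded as $s\to1^+$. If $\pi\not\cong\pi'$, Rankin–Selberg theory shows that this sum is $2\log\frac1{s-1}+O(1)$. So $\pi\cong\pi'$. $\square$
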